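\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\sgn}{sgn}

\title[Two conjectures for the cohomology of Grassmannians]{On $q$-binomial coefficients and two conjectures\\ for the cohomology of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
V. Reiner and G. Tudose conjectured in 2003 a formula, in terms of $q$-binomial coefficients, for the Hilbert series of the subalgebra generated by the first $m$ Chern classes in the rational cohomology of a complex Grassmannian. We prove their formula in all cases, and apply it to Bergeron's positivity problem and to maps between Grassmannians of equal dimension. We also complete the proof of the 1974 conjecture of L. O'Neill that motivated their work, which describes all graded endomorphisms of these rings. It follows that the Grassmannian of $k$-planes in $\C^{k+\ell}$ has the fixed point property exactly when $k\ne\ell$ and $k\ell$ is even. The main tools are a vanishing theorem for a complex of partly alternating polynomials, and the surface of divisors of a trinomial.
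\end{abstract}

\maketitle

\section{Introduction}

Bergeron's positivity problem asks whether $\binom{b+c}{b}_q-\binom{a+d}{a}_q$ has nonnegative coefficients when $ad=bc$ and $a$ is the least of the four positive integers. Throughout, we write
$$(q)_n=(1-q)(1-q^2)\cdots(1-q^n)\qquad\text{and}\qquad \binom{n}{k}_q=\frac{(q)_n}{(q)_k(q)_{n-k}}.$$
Zanello \cite{Za} conjectured that the difference is also unimodal, and proved this for $a\le 3$. A theorem of Raicu, Sam, Weyman and Yang \cite{RSWY} gives the same conclusion when $a$ divides $b$ or $c$ (see \cite{GGS}).

The problem compares the Betti numbers of two Grassmannians of the same dimension. Indeed, $\binom{k+\ell}{k}_q$ is the Hilbert series of
$$R_{k,\ell}=\big(\Q[x_1,\dots,x_k]^{S_k}\otimes\Q[y_1,\dots,y_\ell]^{S_\ell}\big)\big/\big(p_r(x)+p_r(y):r\ge1\big),$$
where $p_r$ is the $r$th power sum. This is the rational cohomology ring, with degrees halved, of the Grassmannian of $k$-planes in $\C^{k+\ell}$. It is generated by the Chern classes $e_i=e_i(x)$. When $a=1$, Bergeron's inequality holds because the powers of $e_1$ span a copy of $R_{1,d}$ inside $R_{b,c}$. To go further in this direction, one needs to know the size of the subalgebra $R_{k,\ell}^{(m)}$ generated by $e_1,\dots,e_m$. The following answer was proposed in 2003.

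\begin{conjecture}[Reiner--Tudose \cite{RT}]\label{conjRT}
For $1\le m\le\min(k,\ell)$,
$$\Hilb\big(R_{k,\ell}^{(m)}\big)=1+\sum_{i=1}^m q^i\binom{k}{i}_q\ \sum_{j=0}^{\ell-i}q^{j(k-i+1)}\binom{i+j-1}{j}_q.$$
\end{conjecture}

The two extreme values of $m$ were checked in \cite{RT}, and bases that would imply the formula were conjectured in \cite{PJ}. Reiner and Tudose were led to it by an older question from topology. Call an endomorphism of $R_{k,\ell}$ a \emph{scaling} if, for some $\lambda\in\Q$, it multiplies each degree $i\ge1$ by $\lambda^i$.

\begin{conjecture}[O'Neill \cite{ON}; see also \cite{GH,Ho}]\label{conjON}
Every graded algebra endomorphism of $R_{k,\ell}$ is a scaling or, when $k=\ell$, a scaling composed with the involution that exchanges $x$ and $y$.
\end{conjecture}

Glover and Homer \cite{GH} proved this when $\ell$ is large compared with $k^2$, and for some small $k$. Hoffman \cite{Ho} proved it for all endomorphisms that do not kill $e_1$. To our knowledge, both conjectures have remained open in general.

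In this note we prove them both. We first settle Conjecture \ref{conjRT}, by describing $R^{(m)}_{k,\ell}$ as the kernel of a derivation and then computing an Euler characteristic. As one application, a continuous map between two different Grassmannians of equal dimension has degree zero, unless its target is a projective space. This was known for holomorphic maps \cite{PS}, and for continuous maps under size restrictions \cite{SS}. We then give an independent argument for the case of Conjecture \ref{conjON} left open by Hoffman, and deduce which Grassmannians have the fixed point property.

We do not settle Zanello's unimodality conjecture here. Our formula yields Bergeron's inequality when $b,c\ge(2+\sqrt2)(a-1)$. It also shows that, outside the trivial cases, the inequality never comes from an embedding of $R_{a,d}$ into $R_{b,c}$. It remains to be seen whether our complexes can also establish the bases proposed in \cite{PJ}.

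\section{Proof of the Reiner--Tudose conjecture}

We start by defining a family of complexes. Fix integers $k,\ell,t\ge0$; the parameter $t$ is needed only for an induction. For $0\le i\le\min(k,\ell)$, let $A^i=A^i(k,\ell,t)$ be the space of polynomials
$$F(z;x;y;u)=F(z_1,\dots,z_i;\,x_1,\dots,x_{k-i};\,y_1,\dots,y_{\ell-i};\,u_1,\dots,u_t)$$
over $\Q$ that are alternating in $z$, symmetric in $x$, and symmetric in $y$. Set $A^i=0$ for all other $i$. A homogeneous $F\in A^i$ is given the \emph{weight} $\deg F+i$, and Hilbert series are taken with respect to weight.

Let $X_0=\partial/\partial x_1-\partial/\partial y_1$, and for $j\ge1$ let $X_j$ be multiplication by $x_1^{j-1}$. For $j\ge 0$, define $\delta_j:A^i\to A^{i+1}$ by
$$(\delta_jF)(z_1,\dots,z_{i+1};x;y;u)=\sum_{r=1}^{i+1}(-1)^{r-1}(X_jF)(z_1,\dots,\widehat{z_r},\dots,z_{i+1};\,z_r,x;\,z_r,y;\,u).$$
This map raises the weight by $j$. In a composite $\delta_j\delta_{j'}$, the two operators act on disjoint pairs of variables, and $F$ is invariant under exchanging those pairs. The signs therefore give
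$$\delta_j\delta_{j'}=-\delta_{j'}\delta_j\qquad\text{for all } j,j'\ge0.$$
In particular, each $\delta_j$ is a differential.

For $r\ge1$, multiplication by
$$\pi_r=2p_r(z)+p_r(x)+p_r(y)+2p_r(u)$$
acts on each $A^i$. It commutes with every $\delta_j$; for $j=0$, this is because $X_0\pi_r$ vanishes when $x_1=y_1$. Hence all the $\delta_j$ act on the quotients
$$C^i=C^i(k,\ell,t)=A^i\Big/\sum_{r\ge1}\pi_rA^i.$$
Notice that $C^0(k,\ell,0)=R_{k,\ell}$. Our first goal is a vanishing theorem for these complexes. We prove it for $A$, and then pass to $C$.

\begin{lemma}\label{up}
If $i\ge j\ge1$, then $H^i(A,\delta_j)=0$.
\end{lemma}

\begin{proof}
Since $A(k,\ell,t)=A(k,\ell,0)\otimes\Q[u]$, we may assume $t=0$. Take commuting variables $\xi_r,\eta_r$ and anticommuting variables $\epsilon_r$, for $r\ge0$. Let the monomial
$$\epsilon_{\alpha_1}\cdots\epsilon_{\alpha_i}\,\xi_{\beta_1}\cdots\xi_{\beta_{k-i}}\,\eta_{\gamma_1}\cdots\eta_{\gamma_{\ell-i}}$$
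act on $A^i(k,\ell,0)$ by extracting the coefficient of $z^\alpha x^\beta y^\gamma$. This identifies $\Q[\xi,\eta]\otimes\bigwedge(\epsilon)$ with the direct sum, over all $i,k,\ell$, of the graded duals of the spaces $A^i(k,\ell,0)$. The transpose of $\delta_j$ is then the Koszul differential
$$\epsilon_r\mapsto \theta_{r-j+1},\qquad\text{where}\quad \theta_r=\sum_{\beta+\gamma=r}\xi_\beta\eta_\gamma .$$

The polynomials $\theta_0,\dots,\theta_N$ vanish exactly when the orders of the series $\sum\xi_rT^r$ and $\sum\eta_rT^r$ add up to more than $N$. This locus is a union of linear spaces of codimension $N+1$, so $\theta_0,\theta_1,\dots$ is a regular sequence. The remaining generators $\epsilon_0,\dots,\epsilon_{j-2}$ map to zero. Thus the homology is $\Q[\xi,\eta]/(\theta_0,\theta_1,\dots)\otimes\bigwedge(\epsilon_0,\dots,\epsilon_{j-2})$, which vanishes in homological degrees $\ge j$.
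\end{proof}

The next lemma says that the Koszul homology of the $\pi_r$ consists of smaller complexes of the same kind.

\begin{lemma}\label{tor}
Let $n=k+\ell+t$ and $0\le i\le\min(k,\ell)$.
\begin{enumerate}
\item The sequence $\pi_1,\dots,\pi_{n-i}$ is regular on $A^i$, and $C^i=A^i/(\pi_1,\dots,\pi_{n-i})A^i$.
\item The Koszul homology $H_s(\pi_1,\dots,\pi_n;A^i)$ is zero for $s>i$. For $s\le i$, there are isomorphisms
$$H_s(\pi_1,\dots,\pi_n;A^i)\cong C^{i-s}(k-s,\ell-s,t+s)^{S_s},$$
where $S_s$ permutes the $s$ new $u$-variables. They commute up to sign with $\delta_j$, for every $j\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B$ be the ring of polynomials in the $n-i$ variables of $A^i$ that are symmetric in each of $z$, $x$ and $y$. It is a polynomial ring, and $A^i=\Delta(z)B$, where $\Delta$ is the Vandermonde determinant. Write $\pi_r=\sum_w\mu_ww^r$, where $w$ runs over the variables and $\mu_w\in\{1,2\}$.

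Suppose that $\pi_1,\dots,\pi_{n-i}$ vanish at a nonzero complex point. After we collect equal nonzero coordinates, the nonvanishing of a Vandermonde determinant forces a nonempty sum of the $\mu_w$ to be zero, which is absurd. So these polynomials form a homogeneous system of parameters of $B$, and hence a regular sequence. Now set $Q(T)=\prod_w(T-w)\in B[T]$. The identities $\sum_w\mu_ww^rQ(w)=0$, for $r\ge1$, show that every $\pi_r$ lies in $(\pi_1,\dots,\pi_{n-i})B$.

(2) Let $V$ be the span of $T,T^2,\dots,T^n$. The Koszul complex is $A^i\otimes\bigwedge V$, with differential $\partial T^r=\pi_r$. Thus $\partial\psi=\sum_w\mu_w\psi(w)$ for $\psi\in B\otimes V$. The polynomials
$$T,\dots,T^{n-i},\ TQ,\dots,T^iQ$$
form a $B$-basis of $B\otimes V$, and $\partial$ kills the last $i$ of them. Let $W$ be the $B$-span of these last $i$. By (1), $H_s$ is the reduction modulo the $\pi_r$ of the module of cycles $A^i\otimes_B\bigwedge^sW$. In particular, it vanishes for $s>i$.

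Let $s\le i$ and $M=A^{i-s}(k-s,\ell-s,t+s)^{S_s}$. Rename the $s$ new $u$-variables of $M$ as $z'=(z_1,\dots,z_s)$, and its $z$-variables as $z''=(z_{s+1},\dots,z_i)$. This renaming respects the $\pi_r$. It makes $M$ a free $B$-module with basis $s_\lambda(z')\Delta(z'')$, where $s_\lambda$ runs over the Schur polynomials whose shapes have at most $s$ rows and $i-s$ columns. Put
$$h(T)=\prod_{r=1}^i(T-z_r)\qquad\text{and}\qquad \zeta_r=\frac{T\,Q(T)\,h(T)}{T-z_r},$$
and define a $B$-linear map $\Psi:M\to A^i\otimes\bigwedge^sV$ by
$$\Psi(F)=\frac1{s!\,(i-s)!}\sum_{\sigma\in S_i}\sgn(\sigma)\,\sigma\big(F\,\zeta_1\wedge\cdots\wedge\zeta_s\big).$$
Since the $\zeta_r$ are linearly independent over the field of rational functions, $\Psi(F)$ is the unique alternating combination of their wedge products in which $\zeta_1\wedge\cdots\wedge\zeta_s$ has coefficient $F$.

By Lagrange interpolation, $T^{\nu+1}Q=\sum_rz_r^{\nu}\,\zeta_r/h'(z_r)$ for $0\le\nu<i$. Take $\nu_r=\lambda_r+s-r$. In the alternating element
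$$\Delta(z)\cdot T^{\nu_1+1}Q\wedge\cdots\wedge T^{\nu_s+1}Q,$$
the coefficient of $\zeta_1\wedge\cdots\wedge\zeta_s$ is therefore
$$\pm\frac{\Delta(z)\,\Delta(z')\,s_\lambda(z')}{h'(z_1)\cdots h'(z_s)}=\pm s_\lambda(z')\Delta(z'').$$
So $\Psi$ sends a basis of $M$ to a basis of $A^i\otimes_B\bigwedge^sW$. Reducing modulo the $\pi_r$ gives the required isomorphism.

Finally, the substitution in the definition of $\delta_j$ turns one $x$ and one $y$ into a new $z$. It carries the polynomial $Q(T)h(T)$ for $i$ to the same polynomial for $i+1$, and so it preserves each $\zeta_r$. Hence $\delta_j\Psi(F)$ and $\Psi(\delta_jF)$ are both equal, up to a sign depending only on $i$ and $s$, to the alternation over $S_{i+1}$ of
$$\frac{1}{s!\,(i-s)!}\,z_{i+1}^{j-1}\,F(z'';\,z_{i+1},x;\,z_{i+1},y;\,z',u)\,\zeta_1\wedge\cdots\wedge\zeta_s.$$
This completes the proof.
\end{proof}

\begin{proposition}\label{van}
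For all $k,\ell,t$ and all $i\ge j\ge1$, we have $H^i(C,\delta_j)=0$.
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=0$ there is nothing to prove. Consider the bounded double complex with terms $A^i\otimes\bigwedge^sV$, in total degree $i-s$, and differentials $\delta_j$ and $\partial$. Taking $\delta_j$-cohomology first, we see from Lemma \ref{up} that its total cohomology vanishes in all degrees $\ge j$.

Taking $\partial$-homology first, we get from Lemma \ref{tor} a spectral sequence with
$$E_2^{i,s}=H^{i-s}\big(C(k-s,\ell-s,t+s),\delta_j\big)^{S_s}$$
and differentials $E_r^{i,s}\to E_r^{i+r,\,s+r-1}$. By induction, $E_2^{i,s}=0$ whenever $s\ge1$ and $i-s\ge j$. Fix $i\ge j$. For $r\ge2$, no differential arrives at $E_r^{i,0}$, and those leaving it have zero target. Thus $H^i(C,\delta_j)=E_2^{i,0}=E_\infty^{i,0}=0$.
\end{proof}

From now on, let $t=0$, $k,\ell\ge1$, $n=k+\ell$, and $R=R_{k,\ell}$. For $m\ge0$, set
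$$C_m=C/(\delta_1C+\cdots+\delta_mC).$$
All the $\delta_j$ act on $C_m$, and $C_m^0=R$.

\begin{lemma}\label{quot}
If $j>m\ge0$ and $i\ge j-m$, then $H^i(C_m,\delta_j)=0$. In particular, for $m\ge1$, the complex $(C_{m-1},\delta_m)$ is exact at $C_{m-1}^i$ for all $i\ge1$.
\end{lemma}

\begin{proof}
The case $m=0$ is Proposition \ref{van}. Let $m\ge1$, and assume the result for $N=C_{m-1}$. Let $\omega\in N^i$ be homogeneous, with $\delta_j\omega\in\delta_mN$. We show that $\omega\in\delta_jN+\delta_mN$, by induction on its weight; there is nothing to show in negative weights.

We have $\delta_j\delta_m\omega=-\delta_m\delta_j\omega=0$ and $i+1\ge j-(m-1)$. Hence $\delta_m\omega=\delta_j\omega'$ for some $\omega'\in N^i$, whose weight is smaller by $j-m$. The element $\omega'$ satisfies the same hypothesis as $\omega$, so $\omega'=\delta_j\alpha+\delta_m\beta$ for some $\alpha,\beta$. It follows that $\delta_m(\omega+\delta_j\beta)=0$. Since $i\ge1$, this gives $\omega+\delta_j\beta\in\delta_mN$.
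\end{proof}

We can now describe the subalgebras $R^{(m)}$, where $R^{(0)}=\Q$. By Newton's identities, $R^{(m)}$ is also generated by the classes $p_r=p_r(x)$ with $r\le m$.

\begin{lemma}\label{ker}
For all $m\ge0$, $R^{(m)}$ is the kernel of $\delta_0:R\to C_m^1$.
\end{lemma}

\begin{proof}
Let $f(T)=\prod(T-x_r)$ and $g(T)=\prod(T-y_r)$, so that $fg=T^n$ in $R[T]$. A monic polynomial with the root $z$ factors uniquely as $T-z$ times a monic polynomial. Therefore $A^1=A^0[z]/(f(z),g(z))$, and
$$C^1=R[z]/(f(z),g(z)).$$
For $F\in R$ and $r\ge1$, we have $\delta_rF=z^{r-1}F$. The map $\del_0$ is a derivation on $R$, with $\delta_0p_r=rz^{r-1}$. Thus, for every polynomial $\Phi$,
\begin{equation}\label{chain}
\delta_0\,\Phi(p_1,\dots,p_m)=\sum_{r=1}^m\delta_r\Big(r\,\frac{\partial\Phi}{\partial p_r}\Big).
\end{equation}
This shows that $R^{(m)}$ is contained in the kernel. We prove the converse by induction on $m$.

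Let $m=0$. For $\psi\in R[T]$, let $\iota(\psi)$ be the coefficient of $T^{k-1}$ in the remainder of $Tf'\psi$ upon division by $f$. Differentiating $fg=T^n$ gives $Tf'g=(ng-Tg')f$. So $\iota$ kills all multiples of $f$ and of $g$, and it defines an $R$-linear map $C^1\to R$. It sends $z^{r-1}$ to $p_r$. Hence $\iota(\delta_0F)=(\deg F)F$ for homogeneous $F$, and the kernel of $\delta_0$ is $\Q$.

Let $m\ge1$, and let $F$ be a homogeneous element of the kernel. We use a second induction, on $\deg F$. In $C_{m-1}$ we have $\delta_0F=\delta_mG$, for some $G\in R$ of degree $\deg F-m$. Then $\delta_m\delta_0G=-\delta_0\delta_0F=0$. By Lemma \ref{quot}, $\delta_0G\in\delta_mR$, so $G$ lies in the kernel as well, and therefore $G\in R^{(m)}$. Choose a polynomial $\Phi(p_1,\dots,p_m)$ such that $m\,\partial\Phi/\partial p_m$ represents $G$. By (\ref{chain}), $\delta_0(F-\Phi)=0$ in $C_{m-1}$. We conclude that $F-\Phi\in R^{(m-1)}$.
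\end{proof}

For $0\le s\le\min(k,\ell)$, put
$$\gamma_s=q^{(k-s)(\ell-s)}\binom{k}{s}_q\binom{\ell}{s}_q.$$
Unrestricted sums over $s$ will be over this range, and empty products equal $1$.

\begin{theorem}\label{main}
Conjecture \ref{conjRT} is true. Moreover, for $0\le m\le\min(k,\ell)$,
\begin{equation}\label{formula}
\Hilb\big(R^{(m)}\big)=\sum_s\gamma_s\prod_{i=m+1}^s(1-q^i).
\end{equation}
\end{theorem}

\begin{proof}
Let $P_m(\tau)=\sum_i\Hilb(C_m^i)\,\tau^i$. By Lemma \ref{tor}(1),
$$\Hilb(C^i)=q^{\binom{i+1}2}\frac{(q)_{n-i}}{(q)_i(q)_{k-i}(q)_{\ell-i}}=q^{\binom{i+1}2}\binom{k}{i}_q\binom{n-i}{k}_q=q^{\binom{i+1}2}\sum_s\gamma_s\binom{s}{i}_q.$$
The last equality follows from $\binom ks_q\binom si_q=\binom ki_q\binom{k-i}{k-s}_q$ and the $q$-Vandermonde identity. The $q$-binomial theorem now gives the case $m=0$ of the formula
\begin{equation}\label{P}
P_m(\tau)=\sum_s\gamma_s\prod_{i=m+1}^s(1+\tau q^i).
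\end{equation}

For $m\ge1$, let $K_m$ be the kernel of $\delta_m:R\to C_{m-1}^1$, and let $\kappa_m=\Hilb(K_m)$. By Lemma \ref{quot}, we have an exact sequence
$$0\longrightarrow K_m\longrightarrow C_m\xrightarrow{\ \delta_m\ }C_{m-1}\longrightarrow C_m\longrightarrow0.$$
Hence
\begin{equation}\label{rec}
P_{m-1}(\tau)=P_m(\tau)+\tau q^m\big(P_m(\tau)-\kappa_m\big).
\end{equation}
Assume (\ref{P}) for $m-1$. Setting $\tau=-q^{-m}$ in (\ref{rec}) gives $\kappa_m=\sum_{s<m}\gamma_s$, and then solving (\ref{rec}) for $P_m$ gives (\ref{P}) for $m$. So both formulas hold for all $m$.

Next, we claim that $K_m\subseteq R^{(m)}$. If $G\in K_m$, then $\delta_m\delta_0G=0$ in $C_{m-1}$. Thus $\delta_0G\in\delta_mR$ by Lemma \ref{quot}, and $G\in R^{(m)}$ by Lemma \ref{ker}.

Now consider the map $\delta_0:R^{(m)}\to C_{m-1}^1$. Its kernel is $R^{(m-1)}$, by Lemma \ref{ker}. Its image is $\delta_mR^{(m)}$, by (\ref{chain}). Therefore
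\begin{equation}\label{rec2}
\Hilb\big(R^{(m)}\big)-\Hilb\big(R^{(m-1)}\big)=q^m\Big(\Hilb\big(R^{(m)}\big)-\kappa_m\Big).
\end{equation}
By (\ref{rec}), the series $P_m(-1)$ satisfy the same recursion. For $m=\min(k,\ell)$, we have $R^{(m)}=R$ and $P_m(-1)=\sum_s\gamma_s=\Hilb(R)$. Descending induction on $m$ proves (\ref{formula}).

It remains to recover the expression in Conjecture \ref{conjRT}. Fix $m\ge1$, and write $K=k-m$, $L=\ell-m$, and $\alpha_s=\prod_{i=0}^{s-1}(1-q^{K-i})$. By (\ref{formula}), the right side of (\ref{rec2}) is
$$q^m\sum_{s\ge m}\gamma_s\prod_{i=m+1}^s(1-q^i)=q^m\binom km_q\,S_L,\qquad\text{where}\quad S_L=\sum_{s\ge0}q^{(K-s)(L-s)}\alpha_s\binom{m+L}{m+s}_q.$$
For $L\ge1$, substitute $\binom{m+L}{m+s}_q=\binom{m+L-1}{m+s}_q+q^{L-s}\binom{m+L-1}{m+s-1}_q$. In the second of the two resulting sums, separate the term $s=0$ and shift the index in the others. Since $\alpha_{s+1}=\alpha_s(1-q^{K-s})$, we obtain
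$$S_L=S_{L-1}+q^{L(K+1)}\binom{m+L-1}{L}_q.$$
As $S_0=1$, this gives $S_L=\sum_{j=0}^Lq^{j(K+1)}\binom{m+j-1}{j}_q$, which is what we wanted.
\end{proof}

We close this section with the applications.

\begin{corollary}
For $1\le m\le\min(k,\ell)$, the first algebraic relation among $e_1,\dots,e_m$ in $R_{k,\ell}$ occurs in degree $(k-m+1)(\ell-m+1)+m$. Consequently, Bergeron's inequality holds whenever $b,c\ge(2+\sqrt2)(a-1)$.
\end{corollary}

\begin{proof}
For $m=0$, equation (\ref{formula}) reads $\sum_s\gamma_s(q)_s=1$. Dividing this by $(q)_m$ and subtracting (\ref{formula}), we get
$$\frac1{(q)_m}-\Hilb\big(R^{(m)}\big)=\sum_{s<m}\gamma_s\Big(\prod_{i=s+1}^m\frac1{1-q^i}-1\Big).$$
The term indexed by $s$ begins in degree $(k-s)(\ell-s)+s+1$, which is least for $s=m-1$. This proves the first statement.

Under the hypothesis of the second, $(b-a+1)(c-a+1)\ge bc/2$. So, through degree $bc/2$, we have the coefficientwise relations
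$$\binom{a+d}a_q\le\frac1{(q)_a}=\Hilb\big(R_{b,c}^{(a)}\big)\le\binom{b+c}b_q.$$
The remaining degrees follow by symmetry.
\end{proof}

\begin{corollary}
Let $2\le a<b\le c<d$ and $ad=bc$. Then $R_{a,d}$ does not embed into $R_{b,c}$ as a graded algebra. If a continuous map between complex Grassmannians of equal dimension has nonzero degree, then either the two are isomorphic or the target is a projective space.
\end{corollary}

\begin{proof}
The two rings have the same dimension in each degree $\le a$, so the image of an embedding would be $R_{b,c}^{(a)}$. Setting $q=1$ in (\ref{formula}), we would get
$$\sum_{s\le a}\binom as\binom ds=\sum_{s\le a}\binom bs\binom cs.$$
But $(b-j)(c-j)-(a-j)(d-j)=j(b-a)(c-a)/a$ is positive for $j\ge1$. Hence each term on the right is at least the corresponding term on the left, and strictly larger for $s=2$. This is a contradiction.

A map of nonzero degree is injective on rational cohomology. So it remains to observe that, for $1\le a<b\le c<d$, there is no embedding of $R_{b,c}$ into $R_{a,d}$ either, since the former is larger in degree $a+1$.
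\end{proof}

\section{Proof of O'Neill's conjecture}

We first recall the known part of Conjecture \ref{conjON}.

\begin{lemma}[\cite{Ho}]\label{hoff}
Let $\phi$ be a graded algebra endomorphism of $R_{k,\ell}$ with $\phi(e_1)\ne0$. Then $\phi$ is a scaling, or $k=\ell$ and $\phi$ is a scaling composed with the involution that exchanges $x$ and $y$.
\end{lemma}

We must show that an endomorphism that kills $e_1$ kills all elements of positive degree. This is clear if $\min(k,\ell)=1$, so assume $2\le k\le\ell$. Let $n=k+\ell$ and $\Lambda=\Q[e_1,\dots,e_k]$. Write the remainder of $-T^n$ upon division by $f(T)=\prod(T-x_r)$ as
$$\rho_{\ell+1}T^{k-1}+\cdots+\rho_{n-1}T+\rho_n,$$
where $\rho_r\in\Lambda$ has degree $r$. Eliminating $g$ from the relation $fg=T^n$ gives
$$R=R_{k,\ell}=\Lambda/(\rho_{\ell+1},\dots,\rho_n).$$
Recall that the Schur polynomials $s_\lambda$ with $\lambda_1\le\ell$ map to a basis of $R$, and that the others map to zero. The former span the symmetric polynomials whose degree in $x_1$ is at most $\ell$. Thus:
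\begin{equation}\label{inj}
\text{if $0\ne v\in\Lambda$ has degree at most $\ell$ in $x_1$, then $v\ne0$ in $R$.}
\end{equation}

Identify $\C^k$ with the space of monic polynomials of degree $k$, and put $u=\rho_{n-1}$ and $w=\rho_n$. Let $X\subseteq\C^k$ be the zero set of $\rho_{\ell+1},\dots,\rho_{n-2}$, and let $Y=X\cap\{u=0\}$. So $X$ consists of the divisors of the trinomials $T^n+uT+w$, and $Y$ of the divisors of the binomials $T^n+w$.

\begin{lemma}\label{XY}
The variety $X$ is an irreducible surface. Every element of $\Lambda$ that vanishes on $Y$ is zero in $R$.
\end{lemma}

\begin{proof}
Each component of $X$ has dimension at least $2$, and the map $(u,w):X\to\C^2$ is finite. Hence each component maps onto $\C^2$. Away from the discriminant, this map is the covering whose fibers are the $k$-element sets of roots. The polynomial $T^n+T$ has nondegenerate critical points and distinct critical values. So the monodromy group of the roots is transitive and contains a generating set of transpositions for a transitive subgroup; that is, it is $S_n$. The covering is therefore connected, and $X$ is irreducible.

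The scheme defined by $\rho_{\ell+1},\dots,\rho_{n-1}$ is a complete intersection curve. Away from the origin it is \'etale over the $w$-line, because $T^n+w$ has distinct roots for $w\ne0$. Being Cohen--Macaulay and generically reduced, it is reduced. This proves the second statement.
\end{proof}

We also need to know the possible solutions of one differential equation. Let $D=\sum_rx_r^2\,\partial/\partial x_r$.

\begin{lemma}\label{eig}
Let $0\ne v\in\Lambda$ be homogeneous of degree $i$, where $1\le i\le k$, and let $m$ be its degree in $x_1$. If $Dv=\sigma e_1v$ for some constant $\sigma$, then $i=k$ and $\sigma=m\le2$.
\end{lemma}

\begin{proof}
Comparing the coefficients of $x_1^{m+1}$ gives $\sigma=m$. The polynomials of degree at most $m$ in each variable form the $k$th tensor power of the $(m+1)$-dimensional irreducible $\mathfrak{sl}_2$-module, with raising operator $D-me_1$. This operator is injective in degrees less than $km/2$. Hence $km/2\le i\le k$. So $m\le2$, and if $m=2$ then $i=k$. If $m=1$, then $v$ is a multiple of $e_i$, and $(D-e_1)e_i=-(i+1)e_{i+1}$ vanishes only for $i=k$.
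\end{proof}

\begin{theorem}\label{endo}
Conjecture \ref{conjON} is true.
\end{theorem}

\begin{proof}
By Lemma \ref{hoff}, we may assume that $\phi(e_1)=0$. Since $R$ and $\Lambda$ agree in degrees $\le\ell$, each $\phi(e_i)$ lifts uniquely to some $v_i\in\Lambda$ of degree $i$. We want to prove that all the $v_i$ are zero.

Let $\varphi:\C^k\to\C^k$ be the polynomial map with $e_i\circ\varphi=v_i$. Each $\rho_r\circ\varphi$ is zero in $R$ and has degree $r$, so it lies in the ideal $(\rho_{\ell+1},\dots,\rho_r)$. Therefore $\varphi(X)\subseteq X$, and there are constants $\alpha,\beta,\gamma$ such that, on $X$,
$$u\circ\varphi=\alpha u\qquad\text{and}\qquad w\circ\varphi=\beta w+\gamma e_1u.$$
If $\beta=0$, then $\varphi$ sends every point of $Y$ to a divisor of $T^n$, that is, to the origin. In this case all the $v_i$ vanish on $Y$, and we are done by Lemma \ref{XY}. We assume from now on that $\beta\ne0$, and look for a contradiction.

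Suppose that $\alpha\ne0$. Then the origin is the only point of $X$ sent to the origin. Being graded, $\varphi:X\to X$ is finite, and hence surjective, since $X$ is irreducible. But $e_1\circ\varphi=0$, while $e_1$ does not vanish identically on $X$, by Lemma \ref{XY}. We conclude that $\alpha=0$.

Thus $\varphi$ maps $X$ into $Y$, and therefore into a single irreducible component of $Y$. Such a component consists of the polynomials $\prod_r(T-t\omega_r)$, for $t\in\C$, where $\omega_1,\dots,\omega_k$ are fixed distinct $n$th roots of unity. On it, each $e_i^n$ is a constant multiple of $w^i$. Hence there are constants $\kappa_i$ such that
\begin{equation}\label{power}
v_i^{\,n}=\kappa_i\,(\beta w+\gamma e_1u)^i\qquad\text{on }X.
\end{equation}

Near a point of $Y$ with $w\ne0$, the functions $u,w$ are local coordinates on $X$. Differentiating $x_r^n+ux_r+w=0$, we find that $\partial x_r/\partial u=x_r^2/(nw)$ at this point. If $\kappa_i\ne0$, the logarithmic derivative of (\ref{power}) with respect to $u$ shows that $Dv_i-(i\gamma/\beta)e_1v_i$ vanishes on $Y$. If $\kappa_i=0$, then $v_i=0$ by Lemma \ref{XY}. In both cases,
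\begin{equation}\label{de}
Dv_i-(i\gamma/\beta)\,e_1v_i\ \text{ is zero in }R.
\end{equation}
For $i<\ell$, this polynomial has degree at most $\ell$, so it is already zero in $\Lambda$. Lemma \ref{eig} then gives $v_i=0$ for all $i<k$.

Write $v=v_k$. At a point of $Y$ with $w\ne0$, the polynomial $T^k+(-1)^kv$ divides $T^n+\beta w$. It follows that $v\ne0$, that $k$ divides $n$, and that
\begin{equation}\label{abs}
|v|^{n/k}=|\beta w|\qquad\text{on }Y.
\end{equation}
Since $\phi$ is an endomorphism, $T^k+(-1)^kv$ also divides $T^n$ in $R[T]$. Hence
\begin{equation}\label{nil}
v^{n/k}=0\qquad\text{in }R.
\end{equation}

We first consider the case $k<\ell$. Then $\ell\ge2k$, and by Lemma \ref{eig}, $v$ has degree $m\le2$ in $x_1$. If $m=1$ or $k\ge3$, then $mn/k\le\ell$, so (\ref{nil}) contradicts (\ref{inj}). If $m=k=2$, the equation $Dv=2e_1v$ makes $v$ a multiple of $(x_1-x_2)^2$. By (\ref{abs}), any two distinct $n$th roots of unity would then be the same distance apart, which is false since $n\ge6$.

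Now let $k=\ell$, so that $v^2=0$ in $R$. Write $v=\sum_{\lambda\vdash k}c_\lambda s_\lambda$, with $c_\lambda\in\Q$. A partition of $k$ with at most two rows is its own complement in the $2\times k$ rectangle. So the coefficient of $s_{(k,k)}$ in $v^2$ is the sum of the $c_\lambda^2$ over these partitions. Likewise, the coefficient of $s_{(2^k)}$ is the sum of the $c_\lambda^2$ over the partitions with at most two columns. Hence $c_\lambda=0$ for all $\lambda$ of either kind.

In particular, $c_{(k)}=0$, so $v$ has degree less than $k$ in $x_1$. By (\ref{inj}), the polynomial in (\ref{de}) is then zero in $\Lambda$ for $i=k$ as well. By Lemma \ref{eig}, $v$ has degree at most $2$ in $x_1$, and so it involves only partitions with at most two columns. Thus $v=0$, and this last contradiction proves the theorem.
\end{proof}

The passage from Theorem \ref{endo} to fixed points is the one used in \cite{ON,GH}. We include it for completeness.

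\begin{corollary}
Let $k,\ell\ge1$. Every continuous self-map of the Grassmannian of $k$-planes in $\C^{k+\ell}$ has a fixed point if and only if $k\ne\ell$ and $k\ell$ is even.
\end{corollary}

\begin{proof}
Let $k\ne\ell$. By Theorem \ref{endo}, a self-map induces a scaling by some $\lambda$, which is an integer because $e_1$ generates the second integral cohomology group. The Lefschetz number of the map is the value of $\binom{k+\ell}{k}_q$ at $q=\lambda$. The zeros of this polynomial are roots of unity different from $1$, and $-1$ is a zero only if $k$ and $\ell$ are both odd. So if $k\ell$ is even, the Lefschetz number is nonzero and there is a fixed point.

Conversely, if $k=\ell$, the map taking orthogonal complements has no fixed point. If $k\ell$ is odd, then $\C^{k+\ell}$ has a quaternionic structure, which preserves no subspace of odd dimension.
\end{proof}

\section{Acknowledgements}

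This note grew out of the comparison problem studied in \cite{Za}, and it borrows several ideas. The spaces $A^i$ are modeled on Solomon's description of invariant differential forms \cite{So}, and $\delta_1$ is analogous to the alternating complex of multiple point spaces of Goryunov and Mond \cite{GM}. The duality in Lemma \ref{up} is the functional realization of Feigin and Stoyanovsky \cite{FS}. Lifting an endomorphism to $\Lambda$ and comparing the relations degree by degree goes back to \cite{ON,GH}. The curve $Y$ is the spectrum of the quantum cohomology ring of the Grassmannian \cite{ST}. The use of $\mathfrak{sl}_2$ in Lemma \ref{eig} is the classical argument for the unimodality of $q$-binomial coefficients (see \cite{Pr}).

\end{document}
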